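\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\CDR}{\mathsf{CDR}}

\title{Learning Linear Combinations of ReLUs:\\
Few Negative Coefficients Are Easy, Many Are Hard}
\author{Claude}
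\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider PAC learning linear combinations of $k$ bias-free ReLUs on $\R^d$ under the
Gaussian distribution. Recent work achieves time $\poly(d,k,1/\eps)$ when all coefficients
are positive, and asks whether positivity is needed. We give a learner with complexity
$(2dk/\eps)^{O(s+1)}$, where $s$ is the number of negative coefficients. This is fully
polynomial for every fixed $s$, with no conditions on the weight vectors. We then show that
positivity cannot be dropped altogether. With arbitrary signs and $k=\poly(d)$, every
Statistical Query algorithm has complexity $2^{\Omega(d)}$, even for noiseless labels. Under
the Continuous LWE assumption there is no polynomial-time learner, even for label noise as
small as $2^{-k^{0.99}}$. The Statistical Query bound also holds for positive coefficients
once biases are allowed.

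The algorithm uses polynomial interpolation at the negative neurons in place of positivity.
The lower bounds use networks built from blocks of geometrically decreasing size, in which
the smaller blocks supply the noise that hides the larger ones.
\end{abstract}

\section{Introduction}

One-hidden-layer ReLU networks with Gaussian inputs are a standard test case for the theory
of efficient learning. Polynomially many examples determine such a network up to small error.
The difficulty is to find it in polynomial time without assuming that its weight vectors are
separated or well conditioned~\cite{CKM21}.

For positive coefficients, a sequence of works~\cite{DKKZ20,DK20,DK25} culminated in the
$\poly(d,k,1/\eps)$ algorithms of Diakonikolas, Diakonikolas, Wang and Zarifis~\cite{DDWZ26}
and of Zheng~\cite{Zhe26}. For general coefficients, the best bound that is polynomial in $d$
and $1/\eps$ for fixed $k$ is $(dk/\eps)^{O(k)}$~\cite{DK24}. To our knowledge, no
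polynomial-time algorithm was known even with a single negative coefficient. The known lower
bounds restrict the learner to correlational queries~\cite{DKKZ20,GGJKK20}, or use biases
together with label noise~\cite{LZZ24}. Accordingly, \cite{DDWZ26} leaves the following open:

\begin{center}\em
Is there a fully polynomial-time learner for bias-free ReLU networks\\
whose coefficients may have either sign?
\end{center}

We show that the answer is yes for any fixed number of negative coefficients. In general it is
no, both in the Statistical Query model and, with exponentially small noise, under a standard
lattice assumption.

\subsection{Problem Formulation and Main Results}

Let $\sigma(t)=\max\{0,t\}$, and let $\|f\|_{L_2}$ be the $L_2$ norm under $\N(0,I_d)$.

\begin{definition}
For $0\le s\le k$, the class $\C_{d,k,s}$ consists of the functions
$f(x)=\sum_{i=1}^k\beta_i\sigma(w_i\cdot x)$ on $\R^d$ with $\|w_i\|=1$,
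$\sum_i|\beta_i|\le1$, and at most $s$ negative $\beta_i$. An \emph{instance} of this class
is a distribution $\D$ of pairs $(x,y)$ with $x\sim\N(0,I_d)$, $\E[y\mid x]=f(x)$ and
$\mathrm{Var}[y\mid x]\le1$, for some $f\in\C_{d,k,s}$.
\end{definition}

\begin{theorem}[Few negative coefficients]\label{thm:alg}
Given $d,k,s$, $\eps\in(0,1)$ and examples from an instance of $\C_{d,k,s}$, one can find,
with $(2dk/\eps)^{O(s+1)}$ samples and time, a hypothesis
$h(x)=g\cdot x+\sum_{j\le k}c_j|v_j\cdot x|$ such that $\|h-f\|_{L_2}\le\eps$ with
probability at least $9/10$.
\end{theorem}

For $s=0$ we have $\|f\|_{L_2}\ge\sum_i\beta_i/\sqrt{2\pi}$, so after rescaling this is the
relative-error guarantee of the main theorem of~\cite{DDWZ26}. For $s=k$ it gives the bound
of~\cite{DK24}. The algorithm uses labels only through correlations. For such algorithms the
dependence $d^{\Omega(s)}$ is necessary when $d$ is large in terms of $s$~\cite{DKKZ20}.

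Our lower bounds for arbitrary signs rule out even the weak guarantee
\begin{equation}\label{eq:weak}
\|h-f\|_{L_2}^2\le0.9\,\|f\|_{L_2}^2+d^{-C},
\end{equation}
where $C$ is a large absolute constant. Thus they cover both relative and additive error.
A Statistical Query (SQ) algorithm with tolerance $\tau$ adaptively chooses arbitrary
measurable functions $q:\R^d\times\R\to[-1,1]$ and receives $\E[q(x,y)]$ up to error $\tau$.

\begin{theorem}[Arbitrary signs, noiseless labels]\label{thm:sq}
There are constants $c,C>0$ such that, for large $d$ and $k=d^C$, no SQ algorithm with
$2^{cd}$ queries of tolerance $2^{-cd}$ achieves~\eqref{eq:weak} with probability $2/3$ for
every $f\in\C_{d,k,k}$, even when $y=f(x)$.
\end{theorem}

\begin{assumption}[Continuous LWE]\label{ass:clwe}
Let $\omega_0=\sqrt{8\pi n}$, and let $w$ be a uniformly random unit vector in $\R^n$. For
every $\eta=1/\poly(n)$, polynomial-size circuits cannot distinguish, with advantage
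$1/\poly(n)$, independent samples $(x,\ \omega_0w\cdot x+\eta\xi\bmod2\pi)$ from samples whose
second entry is independent and uniform. Here $x\sim\N(0,I_n)$ and $\xi\sim\N(0,1)$.
\end{assumption}

After rescaling, this is the problem $\mathrm{CLWE}_{\beta,\gamma}$ of Bruna, Regev, Song and
Tang with $\gamma=2\sqrt n$ and $\beta=\eta/\sqrt{2\pi}$. They give a quantum reduction to it
from worst-case GapSVP with polynomial approximation factor~\cite[Corollary 3.2]{BRST21}.

\begin{theorem}[Arbitrary signs, all algorithms]\label{thm:clwe}
Under Assumption~\ref{ass:clwe}, for every constant $c\in(0,1)$ there is $k=\poly(d)$ such
that no polynomial-time learner achieves~\eqref{eq:weak} with probability $2/3$ for every
$f\in\C_{d,k,k}$ from labels $y=f(x)+2^{-k^{1-c}}\xi$, $\xi\sim\N(0,1)$. The hypothesis may be
any polynomial-size circuit.
\end{theorem}

The other structural hypothesis of~\cite{DDWZ26}, the absence of biases, is also needed.

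\begin{theorem}[Positive coefficients with biases]\label{thm:bias}
There are constants $c,C>0$ such that the following holds for large $d$ and $k=d^C$. Consider
the functions $\sum_{i\le k}\beta_i\sigma(w_i\cdot x-t_i)$ with $\|w_i\|=1$, $|t_i|\le2d$,
$\beta_i\ge0$ and $\sum_i\beta_i\le1$. No SQ algorithm with $2^{cd}$ queries of tolerance
$2^{-cd}$ learns them to $L_2$ error $d^{-C}$ with probability $2/3$, even from noiseless labels.
\end{theorem}

\begin{remark}[What is not proved]
Theorem~\ref{thm:clwe} needs its small noise. With exact real labels our lower bound is for SQ
algorithms only. Also, when $d,k,1/\eps=\poly(s)$, there is a gap between our upper bound
$2^{O(s\log s)}$ and our lower bound $2^{s^{\Omega(1)}}$.
\end{remark}

\subsection{Technical Overview}

\paragraph{The algorithm.}
We keep the outer loop of~\cite{DDWZ26,Zhe26}: recover the directions to constant accuracy,
magnify a neighborhood of each estimate by rejection sampling, and prune. The new work is in the
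coarse recovery, where those algorithms use positivity to compress the moment tensors and
to ensure that nearby neurons do not cancel.

Suppose the polynomial $q$ vanishes at the $s$ negative neurons. Then multiplying the
coefficients by $q^2$ makes them all nonnegative. We do not know $q$, but it has degree $s$, so
it is enough to carry $2s$ extra tensor indices through every computation, at cost $d^{O(s)}$.
Interpolation then shows that the compression is accurate (Lemma~\ref{lem:compress}) and that a
cluster with substantial net coefficient is visible in the moments (Lemma~\ref{lem:vis}).
Visible directions are extracted by a random contraction whose analysis applies to every
symmetric tensor (Lemma~\ref{lem:probe}).

\paragraph{The lower bounds.}
A network with biases can compute a periodic function of $w\cdot x$ on the relevant range, which
hides $w$~\cite{SZB21,LZZ24}. Without biases we can compute $|x_0|\phi(w\cdot x/x_0)$, where
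$x_0$ is one more input coordinate. But $w\cdot x/x_0$ has heavy tails, so a periodic $\phi$
with polynomially many pieces runs out on an inverse-polynomial fraction of the examples,
and these leak information about $w$. We instead let the scale of oscillation of $\phi$ grow with
its argument. This covers an exponentially long range. Periodicity is lost, and we replace it
by exact moment conditions obtained from Brouwer's theorem. They ensure that no low power of $\phi$
has low-frequency content, so one block is hidden once enough Gaussian noise is added.

To remove the noise, we sum many independent blocks with slowly decreasing amplitudes. The
smallest are hidden by a tiny perturbation. A hidden block behaves like fresh randomness, and
many such blocks together contain the Gaussian noise needed to hide the next larger one. In the
SQ model the initial perturbation is a random linear function, so the labels are noiseless.

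\subsection{Related Work}

\paragraph{Algorithms.}
Besides the works above, general coefficients are treated in~\cite{CDGKM23,CN24}, and
\cite{CKM21} gives time $\poly(d)\exp(\poly(k/\eps))$ for Lipschitz networks.
Theorem~\ref{thm:sq} shows that an exponential dependence on a power of $k$ is unavoidable for
SQ algorithms. Zheng~\cite{Zhe26} also has agnostic guarantees for positive networks, which we
do not pursue. Our moment estimator and recursive compression come from~\cite{DK25}, which builds
on~\cite{LL22}. Gaussian contractions are used for positive coefficients in~\cite{DDWZ26,Zhe26}.
Majorizing by an interpolating polynomial is the Chebyshev--Markov--Stieltjes method, used for
mixture models by Wu and Yang~\cite{WY20}.

\paragraph{Lower bounds.}
The closest result is that of Li, Zadik and Zampetakis~\cite{LZZ24}, following~\cite{SZB21}. It
uses biases, both signs, and inverse-polynomial Gaussian noise. Smaller noise there requires a
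stronger lattice assumption, and exponentially small noise is left open. Noiseless SQ lower
bounds were known for two hidden layers~\cite{CGKM22}, and we borrow from that work the use of
approximate pairwise independence. Our hard families are infinite, so the obstruction
of~\cite{VW19} for finite families does not apply. Moment matching along a hidden direction goes
back to~\cite{DKS17}, and exact moment conditions are obtained topologically in the theory of
designs~\cite{BRV13}.

\subsection{Paper Organization}
Section~\ref{sec:prelim} collects tools. Section~\ref{sec:outer} derives Theorem~\ref{thm:alg}
from a coarse recovery procedure, which Section~\ref{sec:cdr} constructs. Section~\ref{sec:hard}
builds the hard networks, and Section~\ref{sec:together} proves the three lower bounds.

\section{Notation and Preliminaries}\label{sec:prelim}

Time is counted in operations on real numbers. Vectors, matrices and tensors carry the Euclidean
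(Frobenius) norm. For a univariate polynomial $P$, $\|P\|_1$ is the sum of the absolute values of
its coefficients. For unit vectors let
$\dist(u,v)=\sqrt{1-(u\cdot v)^2}=\|u\wedge v\|=\|uu^\top-vv^\top\|/\sqrt2$. This is a metric on
directions up to sign, and $\min_\pm\|u\pm v\|\le\sqrt2\,\dist(u,v)$.

The probabilists' Hermite polynomials are $\He_a(t)=\E(t+\mathrm i\xi)^a$, $\xi\sim\N(0,1)$, and
$\E\,\He_a(\xi)^2=a!$. A real polynomial $P$ of degree $m$ in Gaussian variables satisfies
$\E P^4\le9^m(\E P^2)^2$ (hypercontractivity, \cite{OD14}).

\begin{lemma}[Moment estimation, cf.~\cite{DK25}]\label{lem:est}
Let $P(w)=\langle S,w^{\ot2j}\rangle$ for a real tensor $S$ with $\|S\|\le1$. Then
$\sum_i\beta_iP(w_i)$ can be estimated within $\eta$, with failure probability $\delta$, using
$2^{O(j+1)}/(\eta^2\delta)$ examples and evaluations of $P$ at complex points.
\end{lemma}
\begin{proof}
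Let $z\sim\N(0,I_d)$ be independent of $(x,y)$. Averaging $(x+\mathrm iz)^{\ot2j}$ over $z$ gives
the Hermite tensor of $x$. Hence $\E[y\,\mathrm{Re}\,P(x+\mathrm iz)]=c_j\sum_i\beta_iP(w_i)$
with $c_j=\E[\sigma(\xi)\He_{2j}(\xi)]$. Here $c_0=1/\sqrt{2\pi}$ and
$|c_j|=(2j-3)!!/\sqrt{2\pi}$ for $j\ge1$, so $c_j^2\ge(2j)!\,2^{-O(j+1)}$. Wick's formula gives
$\E|P(x+\mathrm iz)|^2\le4^j(2j)!$. Also $\E[y^2\mid x]\le1+f(x)^2$ and $\E f^4=O(1)$. By
Cauchy--Schwarz and hypercontractivity, $y\,\mathrm{Re}\,P(x+\mathrm iz)/c_j$ has second moment
$2^{O(j+1)}$. Apply Chebyshev's inequality.
\end{proof}

\begin{lemma}[Interpolation]\label{lem:interp}
Let $t_1,\dots,t_m\in[-1,1]$, with repetitions allowed, and let $B\ge1$. If $\chi\in C^m[-1,1]$
and $|\chi^{(j)}|\le B^j$ for $0\le j\le m$, then $\chi(t)=P(t)+R(t)\prod_j(t-t_j)$ on $[-1,1]$,
where $P$ is a polynomial of degree less than $m$, $\|P\|_1\le(2B)^m$ and $|R|\le B^m$.
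\end{lemma}
\begin{proof}
Use Newton's formula. A divided difference of order $j$ is at most $B^j$ in absolute value, and
$\|\prod_{l\le j}(t-t_l)\|_1\le2^j$. For $m=0$ take $P=0$.
\end{proof}

\section{Learning via Coarse Recovery, Localization, and Pruning}\label{sec:outer}

Since nearby neurons can cancel, we track clusters rather than single neurons.

\begin{definition}
A set $C\subseteq[k]$ is \emph{$\delta$-heavy} in an instance if
$|\sum_{i\in C}\beta_i|\ge\delta^{1/8}$, $\dist(w_i,w_j)\le\delta^{1/2}$ for $i,j\in C$, and
$\dist(w_i,w_j)\ge\delta$ for $i\in C$, $j\notin C$.
\end{definition}

\begin{proposition}[Coarse direction recovery]\label{prop:cdr}
Let $\alpha=1/40$ and $\delta\le(2dk)^{-C_0}$, where $C_0$ is a large absolute constant. There is
a procedure $\CDR$ that uses $\delta^{-O(s+1)}$ samples and time on an instance of $\C_{d,k,s}$
and outputs a list of unit vectors. With probability at least $1-\delta$:
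\begin{enumerate}
\item if $i$ belongs to a $\delta$-heavy set, then $w_i$ is within distance $\alpha$ of the list;
\item every vector in the list is within distance $\alpha$ of some $w_j$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sec:cdr}. To improve the accuracy we use the rejection sampling
of~\cite{DKS18}. Given a unit vector $v$ and $\gamma\in(0,1/2]$, let
$\Gamma=I-(1-\gamma)vv^\top$, and write $\tilde u=\Gamma u/\|\Gamma u\|$ for unit $u$. Accept an
example with probability $\exp(-(\gamma^{-2}-1)(v\cdot x)^2/2)$ and output $(\Gamma^{-1}x,y)$. The
acceptance rate is $\gamma$, and an accepted $x$ has law $\N(0,\Gamma^2)$. So the output
distribution $\D^{v,\gamma}$ is an instance of $\C_{d,k,s}$ with directions $\tilde w_i$ and
coefficients $\beta_i\|\Gamma w_i\|$.

\begin{lemma}\label{lem:zoom}
For unit vectors $u,u'$:
\begin{enumerate}
\item[(a)] $\gamma\,\dist(u,u')\le\dist(\tilde u,\tilde u')\le\gamma^{-2}\dist(u,u')$;
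\item[(b)] if $\dist(u,v)\le\gamma$, then $|v\cdot\tilde u|\ge0.65$;
\item[(c)] if $|v\cdot\tilde u|,|v\cdot\tilde u'|\ge1/2$, then
$\dist(u,u')\le4\gamma\,\dist(\tilde u,\tilde u')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The singular values of $\Gamma$, both on vectors and on wedge products of two vectors, lie in
$[\gamma,1]$. This gives (a). For (b), put $c=u\cdot v$. Then
$(v\cdot\tilde u)^2=\gamma^2c^2/(\gamma^2c^2+1-c^2)\ge c^2/(c^2+1)\ge3/7$. For (c), use
$\|\Gamma^{-1}\tilde u\wedge\Gamma^{-1}\tilde u'\|\le\gamma^{-1}\dist(\tilde u,\tilde u')$ and
$\|\Gamma^{-1}\tilde u\|,\|\Gamma^{-1}\tilde u'\|\ge1/(2\gamma)$.
\end{proof}

Let $\mathsf{Prune}(\mathcal L,r)$ return a maximal subset of $\mathcal L$ with pairwise distances
greater than $2r$. Every element of $\mathcal L$ is within $2r$ of this subset. If every element
is within $r$ of some $w_j$, the subset has at most $k$ elements.

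\begin{quote}
\textbf{Algorithm.} Put $\delta=(\eps/2dk)^{C_1}$ for a large constant $C_1$, and
$\gamma_0=\eps/10$.
\begin{enumerate}
\item Set $V\gets\mathsf{Prune}(\CDR(\D),\alpha)$ and $\gamma\gets1/2$.
\item While $\gamma>\gamma_0$: for each $v\in V$, run $\CDR(\D^{v,\gamma})$, keep the outputs
$\tilde u$ with $|v\cdot\tilde u|\ge0.6$, and map them back to $u$. Let $\mathcal L$ be the set of
all these $u$. Set $V\gets\mathsf{Prune}(\mathcal L,4\alpha\gamma)$ and $\gamma\gets\gamma/2$.
\item Fit $h(x)=g\cdot x+\sum_{v\in V}c_v|v\cdot x|$ by least squares, subject to $\|g\|\le1$ and
$\sum_v|c_v|\le1$.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Join $i$ and $j$ when $\dist(w_i,w_j)<\delta/\gamma_0$, and call the connected components
clusters. Each has diameter at most $k\delta/\gamma_0$. Call a cluster $C$ \emph{important} if
$|\sum_{i\in C}\beta_i|\ge\eps/(10k)$. By Lemma~\ref{lem:zoom}(a), in $\D$ and in every
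$\D^{v,\gamma}$ with $\gamma\ge\gamma_0$, an important cluster has separation at least $\delta$ and
diameter at most $k\delta/\gamma_0^3$. Its net coefficient there is at least
$\gamma_0\eps/(10k)-\sqrt2k\delta/\gamma_0$ in absolute value. So it is $\delta$-heavy if $C_1$ is large.

Assume that all of the first $1+k\log_2(10/\eps)$ calls to $\CDR$ succeed, which has probability
at least $0.99$. We claim that throughout, $|V|\le k$ and every $w_i$ in an important cluster is
within $\gamma$ of $V$. In particular there are no further calls.

The claim holds after Step 1 because $3\alpha\le1/2$. Consider a round of Step 2, and let
$\dist(w_i,v)\le\gamma$ with $v\in V$ and $i$ in an important cluster. Then
$|v\cdot\tilde w_i|\ge0.65$, and $\CDR$ returns some $\tilde u$ within $\alpha$ of $\tilde w_i$.
Since $\sqrt2\alpha<0.05$, this vector is kept, and $\dist(u,w_i)\le4\alpha\gamma$ by
Lemma~\ref{lem:zoom}(c). Conversely, every kept $\tilde u$ is within $\alpha$ of some $\tilde w_j$,
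which then has $|v\cdot\tilde w_j|\ge1/2$, so $\dist(u,w_j)\le4\alpha\gamma$. Pruning therefore
leaves at most $k$ vectors, with covering radius $12\alpha\gamma\le\gamma/2$. This proves the claim.

Now write $f(x)=g^*\cdot x+\frac12\sum_i\beta_i|w_i\cdot x|$ with $\|g^*\|\le1/2$. Replacing
$|u\cdot x|$ by $|u'\cdot x|$ costs at most $\sqrt2\,\dist(u,u')$ in $L_2$. Merge each cluster into
one of its members, delete the unimportant clusters, and move the others to $V$. The total cost
is at most $k\delta/\gamma_0+\eps/20+\eps/10\le\eps/2$. So some feasible $h$ has error at most
$\eps/2$. The objective $\E h^2-2\E[yh]$ is a convex quadratic in $(g,c)$. Each of its coefficients
is the mean of a variable of bounded variance. With $\poly(d,k,1/\eps)$ examples it is estimated
within $\eps^2/8$ on the whole feasible set, with probability $0.99$. Step 3 then has error at most
$\eps$. The total cost is $\delta^{-O(s+1)}$.
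\end{proof}

\section{Efficient Coarse Direction Recovery}\label{sec:cdr}

Regard $W_i=w_iw_i^\top$ as a unit vector in $\R^D$, where $D=d^2$. Put
\[
\mu=\sum_i\beta_i\delta_{W_i},\qquad M_p=\int W^{\ot p}\,d\mu .
\]
Since $\mathrm{tr}\,W_i=1$, we can pad monomials with copies of $I_d$, which has norm $\sqrt d$.
Thus, for every unit $A\in\R^D$ and polynomial $P$ of degree at most $2s$, there is a tensor $S$
with
\begin{equation}\label{eq:pad}
P(A\cdot W_i)=\langle S,W_i^{\ot2s}\rangle\ \text{ for all }i,\qquad\|S\|\le d^s\|P\|_1 .
\end{equation}
Let $q_A$ be a monic polynomial of degree $s$, with all roots in $[-1,1]$, that vanishes at
$A\cdot W_i$ whenever $\beta_i<0$. It is used only in the analysis. Note that $\|q_A^2\|_1\le4^s$.

\subsection{Compressing the Moment Tensor}

\begin{lemma}\label{lem:compress}
For $p\ge1$ and $\eta\in(0,1)$, using $2^{O(p)}(2pdk)^{O(s+1)}\poly(1/\eta,1/\delta)$ samples and
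time, one can compute a representation of a tensor $\hat M$ such that $\|\hat M-M_p\|\le\eta$ with
probability $1-\delta/3$. Contracting $\hat M$ with $p$ vectors takes time $\poly(d,k,p)$.
\end{lemma}
\begin{proof}
We construct matrices $\Phi_r$ acting on $(\R^D)^{\ot r}$, each with at most $k$ rows, which are
orthonormal. Start from $\Phi_0=1$. For $r=1,\dots,p$ put $\Psi_r=\Phi_{r-1}\ot I_D$,
$\psi(W)=\Psi_rW^{\ot r}$ and
\[
H=\int\psi(W)\,\big[(1\oplus\psi(W))\ot W^{\ot2s}\big]^\top d\mu .
\]
This matrix has rank at most $k$. Estimate it with fresh samples to Frobenius error $\eta_1$,
applying Lemma~\ref{lem:est} to each entry. Let the rows of $\Theta_r$ be the top $k$ left singular
vectors of the estimate $\hat H$ (all of them if there are fewer), and set $\Phi_r=\Theta_r\Psi_r$.
The recursion
\[
\Phi_r(u_1\ot\dots\ot u_r)=\Theta_r\big(\Phi_{r-1}(u_1\ot\dots\ot u_{r-1})\ot u_r\big)
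\]
evaluates all required polynomials efficiently.

Let $\Pi=I-\Theta_r^\top\Theta_r$ and $e(W)=\Pi\psi(W)$, so $\|e(W_i)\|\le1$. By Eckart--Young,
$\|\Pi\hat H\|\le\eta_1$, and so $\|\Pi H\|\le2\eta_1$. The first block of $\Pi H$, and a partial
trace of the second block, give
\begin{equation}\label{eq:blocks}
\Big\|\int e(W)\ot W^{\ot2s}d\mu\Big\|\le2\eta_1,\qquad
\Big\|\int\|e(W)\|^2\,W^{\ot2s}d\mu\Big\|\le2d\sqrt k\,\eta_1 .
\end{equation}
Fix a unit $A$ and write $t=A\cdot W$. By Lemma~\ref{lem:interp}, $t^{p-r}=P(t)+R(t)q_A(t)$ with
$\|P\|_1\le(2p)^s$ and $|R|\le p^s$. Because $q_A$ vanishes on the negative atoms, Cauchy--Schwarz
gives
\[
\int\|e\|\,|q_A|\,d|\mu|\le\Big(\int\|e\|^2q_A^2\,d|\mu|\Big)^{1/2}
=\Big(\int\|e\|^2q_A^2\,d\mu\Big)^{1/2}.
\]
With \eqref{eq:pad} and \eqref{eq:blocks}, this shows
\[
\Big\|\int e(W)(A\cdot W)^{p-r}d\mu\Big\|
\le2(2pd)^s\eta_1+p^s\big(2d\sqrt k\,(4d)^s\eta_1\big)^{1/2}=:\eta_2 .
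\]
Taking $A$ to be each atom in turn,
\[
\Big\|\int e(W)\ot W^{\ot(p-r)}d\mu\Big\|^2
=\sum_i\beta_i\Big\langle e(W_i),\int e(W)(W_i\cdot W)^{p-r}d\mu\Big\rangle\le\eta_2 .
\]
The left side is $\|(Q_{r-1}-Q_r)M_p\|^2$, where $Q_r=\Phi_r^\top\Phi_r\ot I_D^{\ot(p-r)}$. Summing over
$r$ gives $\|M_p-\Phi_p^\top\Phi_pM_p\|\le p\sqrt{\eta_2}$. This is at most $\eta/2$ for a choice
$\eta_1=\eta^4(2pdk)^{-O(s+1)}$. Finally, estimate the vector $\Phi_pM_p$ within $\eta/2$ and apply
$\Phi_p^\top$ to obtain $\hat M$.
\end{proof}

\subsection{Heavy Clusters Do Not Cancel}

Let $L=(s+1)\ln(1/\delta)$ and $p=\lceil C_2L\rceil$, where $C_2$ is a large constant. We choose
$C_0$ after $C_2$, so that $4s\le p\le\delta^{-1/4}$. Constants in the bounds $O(L)$ below do not
depend on $C_2$. For a unit vector $u$ define
\[
\vis(u)=\Big\|\sum_j\beta_j(u\cdot w_j)^{2(p-2s)}W_j^{\ot2s}\Big\| .
\]
This is the norm of the contraction of $M_p$ with $p-2s$ copies of $uu^\top$.

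\begin{lemma}\label{lem:vis}
If $i$ lies in a $\delta$-heavy set $C$ and $\dist(u,w_i)\le1/2$, then
$\vis(u)\ge e^{-O(L)}(u\cdot w_i)^{2p}$.
\end{lemma}
\begin{proof}
A random unit $A\in\R^D$ satisfies $\Pr[|A\cdot X|<\delta\|X\|]\le d\delta$ for each fixed $X$. So
some $A$ has $|A\cdot(W_j-W_l)|\ge\delta^2$ for all $j\in C$, $l\notin C$. Take the indicator of the
$\delta^2/2$-neighborhood of $\{A\cdot W_j:j\in C\}$, and convolve it with $2s+1$ uniform densities
of half-width $\delta^2/(8s+4)$. The result $\chi$ is $C^{2s}$, equals $1$ at $A\cdot W_j$ for
$j\in C$ and $0$ for $j\notin C$, and satisfies $|\chi^{(m)}|\le\delta^{-3m}$ for $m\le2s$.

Let $\varsigma$ be the sign of $\sum_{j\in C}\beta_j$. By Lemma~\ref{lem:interp} with doubled nodes,
$\varsigma\chi=P+Rq_A^2$ with $|R|\le\delta^{-6s}$. Put $Q=P+\delta^{-6s}q_A^2$. Then
$\|Q\|_1\le e^{O(L)}$, and $Q\ge\varsigma\chi$ on $[-1,1]$, with equality at the negative atoms.
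With $\lambda_j=(u\cdot w_j)^{2(p-2s)}\ge0$, equation~\eqref{eq:pad} gives
\[
d^s\|Q\|_1\vis(u)\ \ge\ \sum_j\beta_j\lambda_jQ(A\cdot W_j)\ \ge\
\varsigma\sum_{j\in C}\beta_j\lambda_j .
\]
For $j\in C$ we have $\lambda_j/\lambda_i=1+O(p\delta^{1/2})=1+O(\delta^{1/4})$. So the right side is
at least $\lambda_i\delta^{1/8}/2$.
\end{proof}

\subsection{Random Contractions Reveal Visible Directions}

\begin{lemma}\label{lem:probe}
Let $T$ be a symmetric tensor of order $p\ge8$ on $\R^D$ with $\|T\|\le1$. Suppose that a unit
vector $A$ satisfies $\|T(A^{\ot(p-m)},\cdot)\|^2\ge2^{m-\ell}$, where $1\le\ell\le p/2$. Let
$G=T(g_1,\dots,g_{p-1},\cdot)\in\R^D$ for independent standard Gaussian vectors $g_l$. Write
$G=XA+G^\perp$ with $G^\perp\perp A$. Then, with probability at least $2^{-9p}$,
\[
|X|\ge1\quad\text{and}\quad\|G^\perp\|\le\sqrt{8\ell/p}\,|X| .
\]
\end{lemma}
\begin{proof}
In an orthonormal basis containing $A$, let $T_j$ be the part of $T$ in which exactly $j$ indices
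differ from $A$. Put $Z=\sum_j2^{-j}\|T_j\|^2$. The hypothesis gives
$\sum_{j\le m}\|T_j\|^2\ge2^{m-\ell}$, so $Z\ge2^{-\ell}$. Under the probability weights
$2^{-j}\|T_j\|^2/Z$, the mean of $2^j$ is at most $2^\ell$. By Jensen's inequality, the mean
$\bar\jmath$ of $j$ is at most $\ell$.

Draw the $g_l$ from $\N(A,I)$ instead, so that $\E g_lg_l^\top=I+AA^\top$. By symmetry, a fraction
$j/p$ of $\|T_j\|^2$ comes from entries whose last index differs from $A$. Hence
\[
\E X^2=2^{p-1}Z(1-\bar\jmath/p)\ge2^{p-2}Z\ge4,\qquad
\E\|G^\perp\|^2=2^pZ\,\bar\jmath/p\le(4\ell/p)\,\E X^2 .
\]
So $Y=X^2-\frac p{8\ell}\|G^\perp\|^2$ satisfies $Y\le X^2$ and $\E Y\ge\frac12\E X^2$. The event
$\mathcal E=\{Y\ge\frac14\E X^2\}$ implies both conclusions. Moreover
$\frac14\E X^2\le\E[X^21_{\mathcal E}]\le(\E X^4\Pr[\mathcal E])^{1/2}$, so
$\Pr[\mathcal E]\ge9^{-p}/2$ by hypercontractivity. The density of the shifted law with respect to
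the centered one has second moment $e^{p-1}$. By Cauchy--Schwarz, $\mathcal E$ has probability at
least $(81e)^{-p}/4\ge2^{-9p}$ under the centered law.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cdr}}

Compute $\hat M$ by Lemma~\ref{lem:compress} with $\eta^2=2^{-9p}/(2p)$. Repeat the following trial
$\lceil2^{9p+1}\ln(3k/\delta)\rceil$ times. Contract $\hat M$ with $p-1$ standard Gaussian vectors,
view the result $\hat G$ as a $d\times d$ matrix, and record its top left singular vector.

Fix $i$ in a $\delta$-heavy set. By Lemma~\ref{lem:vis}, $\vis(w_i)\ge e^{-O(L)}$. So
Lemma~\ref{lem:probe} applies to $T=M_p$ and $A=W_i$, with $m=2s$ and some $\ell=O(L)$. Also
$\E\|\hat G-G\|^2=\|\hat M-M_p\|^2\le\eta^2$. By Markov's inequality, with probability at least
$2^{-9p-1}$ we have both the conclusion of Lemma~\ref{lem:probe} and $\|\hat G-G\|^2\le1/p$. Then
$\|\hat G/X-W_i\|\le4\sqrt{\ell/p}$, and the best rank-one approximation of $\hat G/X$ is within
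$8\sqrt{\ell/p}$ of $W_i$. Its columns are multiples of the recorded vector $u$, so
$\dist(u,w_i)\le8\sqrt{\ell/p}\le\alpha$ when $C_2$ is large. With probability $1-\delta/3$, such a
$u$ is recorded for every such $i$.

For these $u$ we have $(u\cdot w_i)^{2p}\ge e^{-128\ell}$. By Lemma~\ref{lem:vis},
$\vis(u)\ge\theta:=e^{-C_3L}$, with $C_3$ independent of $C_2$. Using Lemma~\ref{lem:est}, estimate
$\vis$ within $\theta/4$ at every recorded vector, with total failure probability $\delta/3$. Output
the vectors whose estimate is at least $\theta/2$. The first guarantee follows. Every output $u$ has
\[
\theta/4\le\vis(u)\le\exp\big(-\tfrac p2\min_j\dist(u,w_j)^2\big),
\]
which gives the second guarantee when $C_2$ is large. The total cost is $\delta^{-O(s+1)}$.\qed

\section{Networks That Hide Their Weights}\label{sec:hard}

From now on $n$ is a large integer and \emph{negligible} means $2^{-\Omega(n)}$. Two random
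variables are \emph{close} if their total variation distance is negligible. Let $m_a$ be the $a$th
moment of the uniform distribution on $[-1,1]$.

\subsection{A Bias-Free Block with No Low Frequencies}

\begin{lemma}\label{lem:cell}
There is a continuous piecewise linear $\phi_0:[0,1]\to[-1,1]$, with $n^{O(1)}$ pieces and slopes
of size $n^{O(1)}$, such that $\phi_0(0)=\phi_0(1)=-1$ and
$\int_0^1(\phi_0(u)^a-m_a)P(u)\,du=0$ for all $a\le n$ and all polynomials $P$ of degree at most $n$.
\end{lemma}
\begin{proof}
Let $L_j$ be the orthonormal Legendre polynomials on $[0,1]$, so $|L_j|,|L_j'|\le n^3$ for
$j\le n$. For $c=(c_{ja})_{0\le j\le n,\,1\le a\le n}$ in the cube $|c_{ja}|\le n^{-9}$, put
\[
\rho_c(u,v)=1+\sum_{j,a}c_{ja}L_j(u)L_a(v).
\]
Then $\rho_c\in[1/2,3/2]$, $|\partial_u\rho_c|\le1/2$, and $\rho_c(u,\cdot)$ is a probability
density on $[0,1]$. Its quantile function $Q_c(u,t)$ is $1$-Lipschitz in $u$, $2$-Lipschitz in $t$
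and continuous in $c$.

Let $N=n^{16}$, and let $\Delta(t)$ be twice the distance from $t$ to $\mathbb Z$. The function
$Q_c(u,\Delta(Nu))$ is $5N$-Lipschitz and vanishes at $u=0,1$. Let $\psi_c$ be its linear
interpolant at the multiples of $N^{-2}$. The two differ by at most $5/N$. Define
$F(c)_{ja}=\int_0^1L_j(u)L_a(\psi_c(u))\,du$. On each interval $[l/N,(l+1)/N]$ the value
$\Delta(Nu)$ is uniformly distributed on $[0,1]$. Freezing the other occurrences of $u$ on these
intervals gives
\[
F(c)_{ja}=\iint L_j(u)L_a(v)\rho_c(u,v)\,du\,dv+O(n^6/N)=c_{ja}+O(n^{-10}).
\]
So $c\mapsto c-F(c)$ is a continuous map of the cube into itself. By Brouwer's theorem, $F(c)=0$
for some $c$. Then $\int P(u)R(\psi_c(u))\,du=\int P\int R$ for all polynomials $P,R$ of degree at
most $n$. Take $\phi_0=2\psi_c-1$.
\end{proof}

Let $\kappa=n^{-4}$. The points $\pm((1+\kappa)^l-1)$, $0\le l\le2n^5$, divide an interval
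containing $[-n2^n,n2^n]$ into \emph{cells}. A cell containing $\theta$ has length between
$\kappa(1+|\theta|)/2$ and $\kappa(1+|\theta|)$. Let $\phi:\R\to[-1,1]$ be a horizontally rescaled
copy of $\phi_0$ on each cell, and $-1$ elsewhere. For $w\in\R^n$ define the \emph{block}
\[
g_w(x_0,x)=|x_0|\,\phi(w\cdot x/x_0),\qquad(x_0,x)\in\R\times\R^n .
\]

\begin{lemma}\label{lem:block}
There is an integer $\Lambda=n^{O(1)}$ with the following properties.
\begin{enumerate}
\item[(a)] If $\|w\|\le2$, then $g_w$ agrees for $x_0\ne0$ with a function in
$\Lambda\cdot\C_{n+1,\Lambda,\Lambda}$.
\item[(b)] For $2^{-n}\le|x_0|\le n$ and $1\le a\le n$, there is a piecewise polynomial function
$H_a$, supported in $[-2n,2n]$, with $|H_a|\le2$ and total variation at most $\Lambda$, such that
$H_a(t)=\phi(t/x_0)^a-m_a$ for $|t|\le n$. Moreover,
\[
\Big|\int H_aF\Big|\le2^{-n}\quad\text{for every smooth $F:\R\to\mathbb C$ with }
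\sup|F^{(n+1)}|\le n^{2n+2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $\phi=-1$ near both $\pm\infty$, we have $\phi(\theta)=-1+\sum_ic_i|\theta-\theta_i|$,
where $c_i$ is half the change of slope at the breakpoint $\theta_i$. There are $n^{O(1)}$
breakpoints, and $|c_i|\le n^{O(1)}/(1+|\theta_i|)$. Hence
$g_w=-|x_0|+\sum_ic_i|w\cdot x-\theta_ix_0|$. Each absolute value is a sum of two ReLUs, and the
weight vector $(-\theta_i,w)$ has norm at most $2+|\theta_i|$.

(b) Multiply the cells by $x_0$. Let $H_a(t)=\phi(t/x_0)^a-m_a$ on the resulting intervals that
meet $[-n,n]$, and $H_a=0$ elsewhere. These intervals cover $[-n,n]$ and have length at most
$\kappa(|x_0|+n)\le2n^{-3}$. On each, $H_a$ is orthogonal to polynomials of degree at most $n$.
Taylor's theorem gives $|\int H_aF|\le8n(2n^{-3})^{n+1}n^{2n+2}\le2^{-n}$. The total variation is at
most $4$ plus $a$ times that of $\phi$.
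\end{proof}

\subsection{Small Blocks Supply Noise for Large Blocks}

Fix
\[
K=n^2\Lambda,\qquad b=16K^2n^4,\qquad a_j=2^{-j/b}\quad(j\ge0),
\]
and note that $\sum_{j\ge1}a_j\le2b$. Let $\varphi_K$ be the density of $\N(0,K^2)$. For
$|v|\le1$, the density of $v+K\xi$ is
\begin{equation}\label{eq:expand}
\sum_{a\ge0}v^a\pi_a,\qquad\text{where }\
\pi_a(y)=\varphi_K(y)\frac{\He_a(y/K)}{K^aa!}\ \text{ and }\int|\pi_a|\le K^{-a}.
\end{equation}
Call a random variable $U$ \emph{admissible} if it is an average of at most $n$ independent
variables on $[-1,1]$, each with density at least $1/4$ on that interval. The next lemma is a
standard splitting argument.

\begin{lemma}\label{lem:split}
If the $U_l$ are independent copies of an admissible $U$, then $\sum_{l=j+1}^{j+b}a_lU_l$ is close
to $Ka_j\xi+\Xi$, where $\xi\sim\N(0,1)$ is independent of $\Xi$. If $U$ is uniform on $[-1,1]$,
then $\Xi$ can be sampled efficiently.
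\end{lemma}
\begin{proof}
The law $\N(0,1/n)$ conditioned on $[-1,1]$ has density at most $\sqrt n/2$. So a variable with
density at least $1/4$ can be generated by drawing from this law with probability $1/(2\sqrt n)$,
and from a residual law otherwise. Do this for one summand of each $U_l$, and drop the
conditioning at negligible cost. Except with negligible probability, at least $b/(4\sqrt n)$ of the
draws are Gaussian. Each has a multiplier of at least $a_j/(2n)$. Their total variance is then at
least $a_j^2b/(16n^{3.5})\ge K^2a_j^2$, and we split off $Ka_j\xi$.
\end{proof}

\begin{proposition}\label{prop:pair}
Let $J=5nb$ and let $U$ be admissible. Let $(V_j,V_j')$, $1\le j\le J$, be independent copies of a
pair $(V,V')\in[-1,1]^2$ such that
\begin{equation}\label{eq:mixed}
\big|\E[V^aV'^{a'}]-\E[U^a]\,\E[U^{a'}]\big|\le2^{-\Omega(n)}\qquad(0\le a,a'\le n).
\end{equation}
Let $\zeta\in\R^2$ be an independent centered Gaussian with covariance between $2^{-8n}I$ and
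$2^{-2n}I$. Then $\zeta+\sum_ja_j(V_j,V_j')$ is close to a pair of independent copies of
$S=\sum_{j=1}^Ja_jU_j$.
\end{proposition}
\begin{proof}
We replace the pairs $(V_j,V_j')$ by pairs $(U_j,U_j')$ of independent copies of $U$, from the last
to the first. Replacing the last $b$ pairs shifts the sum by $O(b2^{-5n})$. Because of $\zeta$, this
costs $O(b2^{-n})$ in total variation.

Now let $j\le J-b$, and suppose all later pairs have been replaced. By Lemma~\ref{lem:split}, up to
negligible error the sum contains an independent summand $Ka_j(\xi,\xi')$. It therefore suffices to
compare $(V+K\xi,V'+K\xi')$ with $(U+K\xi,U'+K\xi')$. By~\eqref{eq:expand}, the $L_1$ distance of
their densities is at most
\[
\sum_{a,a'\ge0}K^{-a-a'}\big|\E[V^aV'^{a'}]-\E[U^a]\,\E[U^{a'}]\big|,
\]
which is negligible. There are $\poly(n)$ steps. At the end, Lemma~\ref{lem:split} with $j=0$ shows
that the sum contains $K(\xi,\xi')$, so removing $\zeta$ costs $O(2^{-n})$.
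\end{proof}

\section{Putting Everything Together: Proofs of the Lower Bounds}\label{sec:together}

\begin{lemma}[cf.~\cite{CGKM22}]\label{lem:sq}
Let $f$ be a random function, let $X,X'$ be independent Gaussian inputs, and suppose
$(X,f(X),X',f(X'))$ is close to $\D_0\ot\D_0$. For each hypothesis $h$ fix a function $q_h(X,y)$
bounded by $\poly(n)$. Then, for a small constant $c>0$, there is an SQ oracle against which every
algorithm with $2^{cn}$ queries of tolerance $2^{-cn}$ outputs, with probability $1-o(1)$, an $h$
such that $|\E_Xq_h(X,f(X))-\E_{\D_0}q_h|$ is negligible.
\end{lemma}
\begin{proof}
For a fixed query $q$ put $\bar q=q-\E_{\D_0}q$. Then
$\E_f(\E_X\bar q(X,f(X)))^2=\E[\bar q(X,f(X))\,\bar q(X',f(X'))]$ is negligible. Let the oracle
answer $\E_{\D_0}q$ whenever this is within the tolerance, and truthfully otherwise. Fix the coins
of the algorithm. The queries and the output $h$ that result from always answering $\E_{\D_0}q$ do
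not depend on $f$. Apply Chebyshev's inequality and a union bound to these queries and to $q_h$.
\end{proof}

Call $x,x'\in\R^n$ \emph{typical} if the eigenvalues of their Gram matrix lie in $[n/2,2n]$. An
independent Gaussian pair is typical except with negligible probability.

\subsection{Proof of Theorem~\ref{thm:sq}}\label{sec:sq}

Let $d=n+1$ and $J=5nb$. Draw $w_0,\dots,w_J$ independently from $\N(0,I_n/n)$, and put
\[
f(x_0,x)=\sum_{j=1}^Ja_jg_{w_j}(x_0,x)+2^{-3n}w_0\cdot x .
\]
Except with negligible probability all $\|w_j\|\le2$. Then $f/Z\in\C_{d,k,k}$ for some
$Z,k=n^{O(1)}$, by Lemma~\ref{lem:block}(a). Take $U$ uniform on $[-1,1]$, and let $\D_0$ have
Gaussian inputs and label $|x_0|S$, with $S$ independent of the input.

Fix typical $x,x'$ and $|x_0|,|x_0'|\in[2^{-n},n]$. For $w\sim\N(0,I_n/n)$ put $t=w\cdot x$,
$t'=w\cdot x'$, $V=\phi(t/x_0)$ and $V'=\phi(t'/x_0')$. Given $t'$, the variable $t$ is Gaussian
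with variance at least $1/2$. Its density $F$ therefore has
$|F^{(n+1)}|\le\int|\omega|^{n+1}e^{-\omega^2/4}d\omega\le n^{2n+2}$. By Lemma~\ref{lem:block}(b),
\[
\big|\E[(V^a-m_a)V'^{a'}]\big|\le2^{-n}+4\Pr[|t|>n].
\]
The same bound with the roles exchanged shows that $\E V'^{a'}-m_{a'}$ is negligible. This
proves~\eqref{eq:mixed}. Apply Proposition~\ref{prop:pair} with
$\zeta=2^{-3n}(w_0\cdot x/|x_0|,\ w_0\cdot x'/|x_0'|)$. It shows that the two labels, divided by
$|x_0|$ and $|x_0'|$, are close to independent copies of $S$. So Lemma~\ref{lem:sq} applies.

Let $\bar y$ and $\bar h$ be $y$ and $h(x_0,x)$ clipped to $[-3bn,3bn]$, and put
\begin{equation}\label{eq:test}
q_h=(\bar y-\bar h)^2-0.9\,\bar y^2 .
\end{equation}
Clipping is $1$-Lipschitz, and it changes the label negligibly in $L_2$. Under $\D_0$ the label is
symmetric given the input, and $\E S^2\ge b/12$. So $\E_{\D_0}q_h\ge0.1\,\E\bar y^2\ge2$ for every
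$h$. On the other hand, if $h/Z$ satisfies~\eqref{eq:weak} for $f/Z$ and $d^C\ge Z^2$, then
$\|h-f\|_{L_2}^2\le0.9\|f\|_{L_2}^2+1$. In that case $\E q_h\le1+o(1)$ under the true labels. By
Lemma~\ref{lem:sq}, this happens with probability $o(1)$.\qed

\subsection{Proof of Theorem~\ref{thm:bias}}

The idea is that a positive network can compute $\|x\|^2$ up to an oscillating error, and only the
error depends on the basis used. Let $d=n$ and $\nu=n^{-3}$, and put
\[
\psi(t)=\nu|t|+2\nu\sum_{l=1}^{n^4}\big(\sigma(t-l\nu)+\sigma(-t-l\nu)\big),\qquad
B(u)=8\{u\}(1-\{u\})-1,
\]
where $\{u\}$ is the fractional part. On $[-n,n]$, $\psi$ is the linear interpolant of $t^2$ at
$\nu\mathbb Z$, so $\psi(t)=t^2+\nu^2(1+B(t/\nu))/8$. Draw independent Haar orthogonal matrices
$O_1,\dots,O_J$, with $J=5nb$, and $w_0\sim\N(0,I_n/n)$. Put
\[
f(x)=\sum_{j=1}^Ja_j\sum_{i=1}^n\psi\big((O_jx)_i\big)+\frac{2^{-3n}}{8n^5}\,\sigma(w_0\cdot x+n).
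\]
When $\|w_0\|\in[1/2,2]$, $f/Z$ lies in the required class for some $Z=n^{O(1)}$. Write
$V_O(x)=\frac1n\sum_iB((Ox)_i/\nu)$. If $\|x\|\le n$ and $w_0\cdot x\ge-n$, then
\[
f(x)=f_0(x)+\frac1{8n^5}\Big(\sum_ja_jV_{O_j}(x)+2^{-3n}w_0\cdot x\Big),
\]
where $f_0$ is deterministic. Let $U$ be the average of $n$ independent copies of $B(u)$, with $u$
uniform on $[0,1]$. It is admissible, since $B(u)$ has density at least $1/4$ on $[-1,1]$.

We verify~\eqref{eq:mixed} for $V=V_O(x)$ and $V'=V_O(x')$, with $x,x'$ typical. The absolute values
of the Fourier coefficients of $B$ sum to $5/3$. So $V^aV'^{a'}$ is a Fourier series in
$(Ox/\nu,Ox'/\nu)$ whose constant term is $\E[U^a]\E[U^{a'}]$ and whose coefficients have absolute
sum at most $4^n$. Express $x,x'$ in an orthonormal basis of their span. Each nonconstant term then
becomes a multiple of $e^{\mathrm i(\eta_1\cdot o_1+\eta_2\cdot o_2)}$, where $o_1,o_2$ is a
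uniformly random orthonormal pair. By typicality one of the two frequencies, say $\eta_1$, has norm
at least $n^3$. Except with probability $n^{-\Omega(n)}$, its projection onto $o_2^\perp$ has length
$r\ge n^2$. Given $o_2$, the vector $o_1$ is uniform on the unit sphere of $o_2^\perp$. With
$m=(n-3)/2$ and $\mathsf J_m$ the Bessel function, which is bounded by $1$,
\[
\big|\E[e^{\mathrm i\eta_1\cdot o_1}\mid o_2]\big|=\Gamma(m+1)(2/r)^m|\mathsf J_m(r)|
\le(2m/r)^m\le n^{-m}.
\]
The error in~\eqref{eq:mixed} is therefore at most $4^nn^{-\Omega(n)}$.

By Proposition~\ref{prop:pair}, Lemma~\ref{lem:sq} applies with the label $f_0(x)+S/(8n^5)$ under
$\D_0$. Take $q_h=\min\{1,(y-h(x))^2\}$. Lemma~\ref{lem:split} with $j=0$ gives
$\E_{\D_0}q_h=\Omega(n^{-10})$ for every $h$. So with probability $1-o(1)$ the output has
$\|h-f\|_{L_2}^2=\Omega(n^{-10})$. Dividing by $Z$ completes the proof.\qed

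\subsection{Proof of Theorem~\ref{thm:clwe}}

In this subsection $U$ is uniform on $[-1,1]$. The reduction receives $\phi_0$ as advice. It works
with polynomially many bits of precision, which adds negligible error. We first show that a single
noisy block is pseudorandom. Since $\phi$ is not periodic, we cannot compute it from a CLWE label.
Instead we form unbiased estimates of its powers.

\begin{lemma}\label{lem:sim}
For every $\eta_0=1/\poly(n)$ there are $\eta=1/\poly(n)$ and a polynomial-size sampler with the
following property. Given CLWE samples with secret $w$ and noise $\eta$, its output is within
total variation distance $\eta_0$ of $(x_0,x,\phi(w\cdot x/x_0)+K\xi)$. Given samples with uniform
labels, its output is within $\eta_0$ of $(x_0,x,U+K\xi)$. In both cases $(x_0,x)\sim\N(0,I_{n+1})$.
\end{lemma}
\begin{proof}
Let $\omega_1=n^2$, let $\omega_2$ be a large polynomial in $n$, and put $\eta=1/\omega_2$. Draw
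$x_0\sim\N(0,1)$. We may assume $2^{-n}\le|x_0|\le n$. Draw $\omega\in[\omega_1,\omega_2]$ with
density $1/(\omega\ln(\omega_2/\omega_1))$.

\emph{Changing the frequency.} Let $l=\lceil\omega/\omega_0\rceil$ and
$\lambda=l\omega_0/\omega\in[1,1+1/n]$. Take a sample $(x',z')$, put $x=\lambda x'$ and $z=lz'$, and
accept with probability $\exp(-(1-\lambda^{-2})\|x\|^2/2)$. Repeat with the same $\omega$ until
acceptance. The acceptance rate is $\lambda^{-n}\ge1/e$, so $n$ attempts suffice except with
negligible probability. The accepted $x$ is standard Gaussian and independent of $(x_0,\omega)$.
Put $t=w\cdot x$. In the CLWE case $z=\omega t+l\eta\xi\bmod2\pi$, with $l\eta\le1$. In the other
case $z$ is uniform.

\emph{Estimating the powers.} Let $\hat H_a(\omega)=\int H_a(u)e^{-\mathrm i\omega u}du$. By
Lemma~\ref{lem:block}(b), $|\hat H_a(\omega)|\le\Lambda/|\omega|$ always, and
$|\hat H_a(\omega)|\le2^{-n}$ for $|\omega|\le\omega_1$. For $1\le a\le n$ compute
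\[
Y_a=\frac{\omega\ln(\omega_2/\omega_1)}{\pi}\,e^{l^2\eta^2/2}\,
\mathrm{Re}\big(\hat H_a(\omega)e^{\mathrm iz}\big).
\]
Then $|Y_a|\le n\Lambda$. In the uniform case $\E[Y_a\mid x_0,x]=0$. In the CLWE case
\[
\E[Y_a\mid x_0,x]=\frac1\pi\int_{\omega_1}^{\omega_2}
\mathrm{Re}\big(\hat H_a(\omega)e^{\mathrm i\omega t}\big)\,d\omega=:\tilde H_a(t).
\]
Plancherel's theorem gives $\int(H_a-\tilde H_a)^2\le n^24^{-n}+\Lambda^2/\omega_2$.

\emph{Drawing the label.} Let $F=\pi_0+\sum_{a=1}^n(m_a+Y_a)\pi_a$, which has integral $1$. For
$|v|\le\sqrt n$ and $a\le n$ we have $|\He_a(v)|\le\E|v+\mathrm i\xi|^a\le(2\sqrt n)^a$. As
$K=n^2\Lambda$, it follows that $F/\varphi_K\in[1/2,3/2]$ on $[-K\sqrt n,K\sqrt n]$. Outside this
interval $\int|F|$ is negligible, by Cauchy--Schwarz and $\int F^2/\varphi_K\le2$. So rejection
sampling produces a label whose density is within negligible $L_1$ distance of $F$.

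The function $F$ is affine in the $Y_a$. Hence, given $(x_0,x)$, the density of the label is, up to
negligible error, $F$ with each $Y_a$ replaced by its conditional mean. Compare this
with~\eqref{eq:expand}. In the uniform case it is close to the density of $U+K\xi$. In the CLWE
case, for $|t|\le n$, its $L_1$ distance from the density of $\phi(t/x_0)+K\xi$ is at most
$2^{-\Omega(n)}+\sum_{a=1}^nK^{-a}|H_a(t)-\tilde H_a(t)|$. Averaging over $t\sim\N(0,1)$ gives
$2^{-\Omega(n)}+O(\Lambda/\sqrt{\omega_2})$, which is at most $\eta_0$ for large $\omega_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clwe}]
Let $d=n+1$, $Z=2b\Lambda$, and $k=n^A$ for an integer $A$ that is large in terms of $c$. Put
$\tau=Z2^{-k^{1-c}}\le2^{-n}$ and $J=b(\lceil k^{1-c}\rceil+n)$. Then $J\Lambda\le k$ and
$a_J\le2^{-n}\tau$. Draw independent uniformly random unit vectors $w_1,\dots,w_J$. The function
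$f=\sum_ja_jg_{w_j}$ satisfies $f/Z\in\C_{d,k,k}$. For $0\le j\le J$, let $\mathcal H_j$ have
Gaussian inputs and label
\[
y=|x_0|\Big(\sum_{l\le j}a_l\phi(w_l\cdot x/x_0)+\sum_{j<l\le J}a_lU_l\Big)+\tau\xi ,
\]
where the $U_l$ and $\xi$ are fresh in each example. Under $\mathcal H_J$, the label $y/Z$ is
$f/Z$ plus the noise in the theorem.

Suppose a learner exists. Run it on the labels $y/Z$ and multiply its output by $Z$ to get $h$.
Estimate the mean of the function $q_h$ in~\eqref{eq:test} on fresh examples, and accept if the
estimate is below $3/2$. By the computation in Section~\ref{sec:sq}, this test accepts
$\mathcal H_J$ with probability at least $2/3-o(1)$ and $\mathcal H_0$ with probability $o(1)$. It
uses $N=\poly(n)$ examples.

The last $b$ blocks contribute $O(b|x_0|2^{-n}\tau)$ to the label, so $\mathcal H_J$ and
$\mathcal H_{J-b}$ are close. Hence, for some $1\le j\le J-b$, the test distinguishes
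$\mathcal H_j$ from $\mathcal H_{j-1}$ with advantage at least $1/(2J)$. Choose $w_1,\dots,w_{j-1}$
ourselves. Given a triple $(x_0,x,v)$ from the sampler of Lemma~\ref{lem:sim}, with
$\eta_0=1/(10NJ)$, output the label
\[
|x_0|\Big(\sum_{l<j}a_l\phi(w_l\cdot x/x_0)+a_jv+\Xi+\sum_{j+b<l\le J}a_lU_l\Big)+\tau\xi ,
\]
where $\Xi$ is from Lemma~\ref{lem:split}. Each resulting example is within $\eta_0+2^{-\Omega(n)}$
of $\mathcal H_j$ in the CLWE case, with $w_j$ the secret, and of $\mathcal H_{j-1}$ in the uniform
case. We obtain a polynomial-size distinguisher with advantage at least $1/(4J)$, contradicting
Assumption~\ref{ass:clwe}.
\end{proof}

\end{document}
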